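# Two Times versus One Time for the Airy$_\beta$ Line Ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** At a fixed time, the top particles of Dyson's Brownian motion with parameter $\beta>0$ obey the Tracy–Widom $\beta$ laws. For $\beta=2$, the joint law at two times is a Fredholm determinant. Shinault and Tracy found that, through order ten, each term of its expansion for distant times is a differential operator applied to the one-time laws. For other $\beta$, including the GOE, that determinant is not available. We compute the two-time law for every $\beta>0$. It is the product of the one-time laws plus the Laplace transform of an entire function, whose Taylor coefficients are explicit differential operators applied to that product. The same formula holds for two levels of the corners process and for the two sides of a doubly interlacing array. It gives the expansion for distant times to all orders, and shows that the covariance at distance $\tau$ is asymptotic to $2/(\beta\tau^2)$.

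**Contents**

1. General introduction
2. The model, three operators and the two-time law
3. Some background on Dunkl operators and Jack polynomials
4. The Hermite transform of an edge event and a useful identity
5. Scaling and asymptotics of the operators $K_i$
6. Proof of the main Theorem 2.1
7. The expansion for distant times and proof of Theorem 2.2
8. Epilogue: $\beta=2$ versus $\beta\ne2$

## 1. General introduction

Dyson's Brownian motion describes the spectrum of a Gaussian matrix whose entries diffuse. The corners process describes the spectrum as rows and columns are added. Both make sense for every $\beta>0$. At one time and one level, the edge was determined by Tracy and Widom [TW] for $\beta=1,2,4$, and by Ramírez, Rider and Virág [RRV] for all $\beta$.

The evolution of the edge is the Airy$_\beta$ line ensemble. It was constructed by Prähofer and Spohn [PS] for $\beta=2$, by Sodin [So] for $\beta=1,2$, by Landon [La] for $\beta\ge1$, and by Gorin, Xu and Zhang [GXZ] for all $\beta>0$; see also Huang and Zhang [HZ]. The paper [GXZ] expresses joint moments of Laplace transforms of the ensemble through Brownian functionals.

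Much more is known for $\beta=2$. Adler and van Moerbeke [AvM1] and Widom [Wi] expanded the two-time distribution of the top line through order $\tau^{-4}$, where $\tau$ is the time separation. Shinault and Tracy [ST] expressed every order in Painlevé II terms. Through order ten, they reduced the terms to combinations of derivatives of the Tracy–Widom law, so that the covariance coefficients become polynomials in its moments. Bornemann [Bo] found a similar structure in finite-size corrections at one time.

For $\beta=1$, Bornemann, Ferrari and Prähofer [BFP] studied the covariance numerically, and concluded that the top line is not the Airy$_1$ process of surface growth. At $\beta=\infty$ the fluctuations are Gaussian, with a covariance computed by Gorin and Kleptsyn [GK].

**Motivation and open questions.** What is the two-time distribution when $\beta\neq2$? How fast do the two times decorrelate? Does the Shinault–Tracy pattern persist to all orders? We know of no formula for this distribution function, and no asymptotic formula for the covariance, at any finite $\beta\ne2$. We answer the three questions for every $\beta>0$.

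A similar structure appears in the recent work of Adler and van Moerbeke on lozenge tilings [AvM2]. Using Hermite expansions and their Fourier transforms, they write the kernel between two lines of a doubly interlacing array in terms of derivative and antiderivative operators acting on the GUE kernel of *one* line. They take the edge limit afterwards, and reduce higher-order terms modulo the Airy equation. In our setting there is no kernel. A generalized Hermite transform replaces the Fourier transform, the one-line distribution function replaces the GUE kernel, and the relations of Lemma 4.1 perform the reduction. No theorem of [AvM2] is used.

Several other ingredients have precedents. The relations of Lemma 4.1 are of Muirhead's type [Mu], and are related to the Bloemendal–Virág equation for spiked matrices [BV] and to the Virasoro constraints of [AvM1]. Dunkl operators were used at the edge in [GXZ], and written in power sums by Sergeev and Veselov [SV]. Jack expansions of dynamical correlations appear in Ha's work [Ha] on the Calogero–Sutherland model.

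## 2. The model, three operators and the two-time law

*The model and main results.* Fix $\beta>0$ and put $\kappa=2/\beta$. The Gaussian $\beta$-ensemble has density

$$\pi_n(x)\propto\prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^n e^{-x_i^2/2\kappa}.$$

Order its points as $\lambda_1\ge\lambda_2\ge\cdots$. By [RRV], $n^{1/6}(\lambda_\ell-2\sqrt n)$ converges in law. Let $F_\ell$ be the limiting distribution function, so that the index $\ell=1$ gives the Tracy–Widom $\beta$ law. Put $\sigma_\ell=\sqrt{F_\ell(1-F_\ell)}$.

These ensembles are linked in two directions.

- *Time.* The law $\pi_n$ is stationary for Dyson's Brownian motion, which exists for all $\beta>0$ [CL]:
$$d\lambda_i=\sqrt{2\kappa}\,dB_i+\Big(\sum_{j\ne i}\frac2{\lambda_i-\lambda_j}-\lambda_i\Big)dt.$$
- *Level.* If $\lambda^{(n)}$ has law $\pi_n$ and the $g_i$ are independent Gamma$(\beta/2)$ variables, the zeros $\lambda^{(n-1)}$ of $\sum_i g_i/(z-\lambda^{(n)}_i)$ have law $\pi_{n-1}$. Iteration gives the corners process; see [GS].

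Let $m\le n_1,n_2$ and $t\ge0$. Run the stationary $m$-particle motion from time $0$ to time $t$. Extend the configuration at time $0$ up to level $n_1$, using the conditional law of the corners process given level $m$. Independently, extend the configuration at time $t$ up to level $n_2$. Call the resulting top levels $\lambda^{\rm I}$ and $\lambda^{\rm II}$.

For $n_1=n_2=m$ these are two times of Dyson's motion. For $t=0$ and $n_1=m$ they are two levels of the corners process. For $t=0$ and $n_1,n_2>m$ they are the outer rows of a doubly interlacing array. We let $m\to\infty$ with

$$m^{1/3}t+\frac{n_1+n_2-2m}{2m^{2/3}}\longrightarrow\tau\in(0,\infty).\tag{2.1}$$

To state the theorems we need three operators. They act on finite sequences $f=(f_0,f_1,\dots)$, where $f_d$ is a symmetric polynomial in $d$ variables. Set $(\mathsf K_if)_0=0$. For $d\ge1$, call one variable $\xi$ and the others $\xi'=(\xi'_1,\dots,\xi'_{d-1})$. Then $(\mathsf K_if)_d$ is the average, over the $d$ choices of $\xi$, of the following expression.

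*(i) Creation of a variable:*
$$\mathsf K_1:\qquad-\kappa\,\xi\,f_{d-1}(\xi').$$

*(ii) A double antiderivative:*
$$\mathsf K_2:\qquad\int_0^\xi(\xi-\zeta)f_d(\zeta,\xi')\,d\zeta.$$

*(iii) A double antiderivative of an interaction term,* with $e_a$ the unit vectors:
$$\mathsf K_3:\quad-\int_0^\xi(\xi-\zeta)\Big[(\kappa-1)\zeta f_d(\zeta,\xi')+\kappa\sum_a\xi'_af_{d-1}(\xi'+\zeta e_a)+\int_0^\zeta f_{d+1}(\zeta',\zeta-\zeta',\xi')\,d\zeta'\Big]d\zeta.$$

We pair these with the operators $D_1=\partial_x$, $D_2=x$, $D_3=1$. For a nonempty word $\mathbf i=(i_1,\dots,i_M)$ in the letters $1,2,3$, put
$$|\mathbf i|=i_1+\dots+i_M,\qquad \mathsf K_{\mathbf i}=\mathsf K_{i_1}\cdots\mathsf K_{i_M},\qquad D_{\mathbf i}=D_{i_1}\cdots D_{i_M}.$$

Let $\mathbf 1=(1,0,0,\dots)$. Then $\mathsf K_{\mathbf i}\mathbf 1=0$ unless $i_M=1$. By induction, $(\mathsf K_{\mathbf i}\mathbf 1)_d$ is homogeneous of degree $|\mathbf i|$ and divisible by $\kappa^d\xi_1\cdots\xi_d$. Hence

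$$b_{\mathbf i,\mathbf j}=\sum_{d\ge1}\frac1{d!}\int_{\mathbb R_+^d}(\mathsf K_{\mathbf i}\mathbf 1)_d\,(\mathsf K_{\mathbf j}\mathbf 1)_d\prod_{a=1}^d\frac{e^{-\xi_a}d\xi_a}{\kappa\xi_a}\tag{2.2}$$

belongs to $\mathbb Q[\kappa]$. With superscripts indicating the variable, define the finite sums

$$\mathcal B_j=\sum_{|\mathbf i|+|\mathbf j|=j}b_{\mathbf i,\mathbf j}\,D^x_{\mathbf i}D^y_{\mathbf j},\qquad j\ge2.$$

**Theorem 2.1.** *Let $\beta>0$ and $\ell,\ell'\ge1$. The functions $F_\ell$ are smooth. For all real $x,y$, the series*
$$\varrho(E;x,y)=\sum_{j\ge2}\frac{E^{j-1}}{(j-1)!}\,\mathcal B_j\big[F_\ell(x)F_{\ell'}(y)\big]$$
*is an entire function of $E$, with $\int_0^\infty|\varrho|\,dE\le\sigma_\ell(x)\sigma_{\ell'}(y)$. Under the scaling (2.1),*
$$\mathbb P\Big(\lambda^{\rm I}_\ell\le2\sqrt{n_1}+n_1^{-1/6}x,\ \ \lambda^{\rm II}_{\ell'}\le2\sqrt{n_2}+n_2^{-1/6}y\Big)\longrightarrow R_\tau(x,y),$$
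*where*
$$R_\tau(x,y)=F_\ell(x)F_{\ell'}(y)+\int_0^\infty e^{-\tau E}\varrho(E;x,y)\,dE.\tag{2.3}$$

Taking $n_1=n_2=m$, we see that $R_\tau$ is the distribution function of $(\mathcal A_\ell(0),\mathcal A_{\ell'}(\tau))$, where $\mathcal A$ is the Airy$_\beta$ line ensemble. The normalization is the one in which $\mathcal A_1$ is the standard Airy process for $\beta=2$.

**Theorem 2.2.** *For every $M\ge2$ there is a constant $C$ such that, for all $\tau>0$ and all $x,y$,*
$$\Big|R_\tau-F_\ell F_{\ell'}-\sum_{j=2}^{M-1}\tau^{-j}\mathcal B_j[F_\ell F_{\ell'}]\Big|\le\frac C{\tau^M}(1+|x|)^C(1+|y|)^C\sigma_\ell(x)\sigma_{\ell'}(y).\tag{2.4}$$
*The first operators are*
$$\mathcal B_2=\kappa\,\partial_x\partial_y,\quad\mathcal B_3=0,\quad\mathcal B_4=\kappa(x+y)\partial_x\partial_y+\tfrac{\kappa^2}2\partial_x^2\partial_y^2,\quad\mathcal B_5=4\kappa(1-\kappa)\partial_x\partial_y.$$
*The covariance has a complete asymptotic expansion in $1/\tau$. Each coefficient is a bilinear form over $\mathbb Q[\kappa]$ in the moments of $F_\ell$ and $F_{\ell'}$, the zeroth included. If $m_\ell$ is the mean of $F_\ell$, then*
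$$\operatorname{Cov}\big(\mathcal A_\ell(0),\mathcal A_{\ell'}(\tau)\big)=\frac\kappa{\tau^2}+\frac{\kappa(m_\ell+m_{\ell'})}{\tau^4}+\frac{4\kappa(1-\kappa)}{\tau^5}+O(\tau^{-6}).\tag{2.5}$$
*For $\beta=2$, all $\mathcal B_j$ with $j$ odd vanish.*

*Remark.* The two theorems say that the expansion for distant times has an entire Borel transform, and that its Borel sum is the exact law at every $\tau>0$.

## 3. Some background on Dunkl operators and Jack polynomials

Let $\mathcal F=\mathbb R[q_1,q_2,\dots]$, graded by $\deg q_k=k$. Give it the inner product in which $\|1\|=1$ and the adjoint of multiplication by $q_k$ is
$$\alpha_k=\kappa k\,\partial/\partial q_k.$$
Put $\alpha_0=0$. Let $\Pi_L$ be the orthogonal projection onto degrees at most $L$. Let $\mathcal N=\sum_kq_k\,\partial/\partial q_k$, which counts the factors of a monomial.

If the $q_k$ are read as power sums, the Jack polynomials $J_\mu$ with parameter $\kappa$ form an orthogonal basis of $\mathcal F$ [Ma, VI.10]. Moreover,
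$$(n)_\mu:=J_\mu(1^n)=\prod_{\square\in\mu}\big(n+\mathrm{ct}(\square)\big),\qquad\mathrm{ct}(i,j)=\kappa(j-1)-(i-1).$$

With $s_{ij}$ the transposition of two variables, the Dunkl operators on polynomials in $w_1,\dots,w_n$ are
$$T_i=\kappa\,\partial_i+\sum_{j\ne i}\frac{1-s_{ij}}{w_i-w_j}.$$
We use the following known facts.

**(A)** [Du, Rö] The $T_i$ commute. The form $[f,g]_n=(f(T)g)(0)$ is an inner product in which $T_i$ is adjoint to $w_i$. The map $U=\exp(-\sum_iT_i^2/2\kappa)$ is an isometry from this space onto the polynomials in $L^2(\mathbb R^n,\pi_n)$, which are dense. It commutes with permutations and with the $T_i$, and $Uw_i=(x_i-T_i)U$.

**(B)** [BF] For partitions with at most $n$ rows,
$$[J_\mu,J_\nu]_n=\delta_{\mu\nu}\|J_\mu\|^2(n)_\mu.$$
The generalized Hermite polynomial $UJ_\mu$ is an eigenfunction of the semigroup of Dyson's motion, with eigenvalue $e^{-t|\mu|}$.

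**(C)** [OO] In the corners process, if $m\le n$ and $\mu$ has at most $m$ rows, then
$$\mathbb E\big[J_\mu(\lambda^{(m)})\mid\lambda^{(n)}\big]\big/(m)_\mu=J_\mu(\lambda^{(n)})\big/(n)_\mu.$$

For a bounded symmetric function $\Phi$ of $n$ variables, let $\phi_\mu$ be its coefficients in the orthonormal basis $UJ_\mu/(\|J_\mu\|\sqrt{(n)_\mu})$. Its *Hermite transform* is the formal series
$$\widehat\Phi(w)=\sum_\mu\frac{\phi_\mu\,J_\mu(w)}{\|J_\mu\|\sqrt{(n)_\mu}}.$$
It is characterized by $[\widehat\Phi,f]_n=\mathbb E[\Phi\,Uf]$ for all polynomials $f$.

**Proposition 3.1.** *Let $\Phi$ and $\Psi$ be bounded symmetric functions of $n_1$ and $n_2$ variables, with coefficients $\phi_\mu$ and $\psi_\mu$. Then*
$$\mathbb E\big[\Phi(\lambda^{\rm I})\Psi(\lambda^{\rm II})\big]=\sum_\mu\theta_\mu\phi_\mu\psi_\mu,\qquad\theta_\mu=\prod_{\square\in\mu}\frac{e^{-t}\,(m+\mathrm{ct}(\square))}{\sqrt{(n_1+\mathrm{ct}(\square))(n_2+\mathrm{ct}(\square))}},$$
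*where $\mu$ runs over partitions with at most $m$ rows.*

*Proof.* Write $p_k=\sum_iw_i^k$. Since $\sum T_i^2$ is adjoint to $p_2$, we have $[e^{p_2/2\kappa}\widehat\Phi,J_\mu]_n=\mathbb E[\Phi J_\mu]$. By (B),
$$\widehat\Phi(w)=e^{-p_2(w)/2\kappa}\sum_\mu\frac{\mathbb E[\Phi J_\mu]}{(n)_\mu}\,\frac{J_\mu(w)}{\|J_\mu\|^2}.$$
It follows from (C) that the transform of $\mathbb E[\Phi(\lambda^{(n)})\mid\lambda^{(m)}]$ is $\widehat\Phi(w_1,\dots,w_m,0,\dots,0)$. This conditional expectation therefore has coefficients $\phi_\mu\sqrt{(m)_\mu/(n)_\mu}$ at level $m$. Apply this to $\Phi$ and $\Psi$, and use the eigenvalues in (B) and Parseval's identity. ∎

## 4. The Hermite transform of an edge event and a useful identity

### 4.1 Two linear relations

From now on $\Phi=\Phi_s$ is the indicator of $\{\lambda_\ell\le s\}$.

**Lemma 4.1.** *The coefficients of $\widehat\Phi$ are smooth in $s$, and*
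$$(T_1+w_1-s)\,T_1\widehat\Phi=0,\qquad\sum_iT_i\widehat\Phi=-\kappa\,\partial_s\widehat\Phi.\tag{4.1}$$

*Proof.* Let $Q$ be a polynomial. Since $\beta>0$, the function $Q/(x_i-x_j)$ is integrable against $\pi_n$. Exchanging $x_i$ and $x_j$ gives
$$\mathbb E\Big[\Phi\,\frac{Q-s_{ij}Q}{x_i-x_j}\Big]=2\,\mathbb E\Big[\Phi\,\frac Q{x_i-x_j}\Big].$$
As $\kappa\,\partial_i\log\pi_n=2\sum_{j\ne i}(x_i-x_j)^{-1}-x_i$, we obtain
$$\mathbb E\big[\Phi\,(x_i-T_i)Q\big]=-\kappa\int\Phi\;\partial_i(Q\pi_n)\,dx.\tag{4.2}$$

Take $i=1$ and $Q=(x_1-s)Uf$. With the other variables fixed, $Q\pi_n$ is absolutely continuous in $x_1$ and vanishes at $s$ and at $\pm\infty$. Also $\Phi$ is constant on each side of $x_1=s$. So (4.2) is zero. By (A), this says $[\widehat\Phi,w_1(w_1+T_1-s)f]_n=0$ for every $f$, which is the first relation.

Next, $\mathbb E[\Phi_sQ]=\int\Phi_0(x)\,(Q\pi_n)(x_1+s,\dots,x_n+s)\,dx$ is smooth in $s$, with derivative $\int\Phi_s\sum_i\partial_i(Q\pi_n)\,dx$. Summing (4.2) over $i$ gives the second relation. ∎

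### 4.2 The transform in terms of its constant term

Put
$$\epsilon=n^{-1/3},\qquad s=2\sqrt n+n^{-1/6}x,\qquad F^n(x)=\mathbb P(\lambda_\ell\le s).$$
Write $\widehat\Phi$ in the variables $q_k=n^{-k/2}p_k$. This gives the formal series
$$u(x)=\sum_\mu\phi_\mu\sqrt{\frac{n^{|\mu|}}{(n)_\mu}}\;\frac{J_\mu}{\|J_\mu\|},$$
whose constant term is $F^n(x)$. For $|\mu|=O(1/\epsilon)$ we have
$$(n)_\mu/n^{|\mu|}=1+O(|\mu|^2/n)=1+o(1).\tag{4.3}$$
Thus, in the degrees that will matter, the norm of $\mathcal F$ is asymptotically the norm of $L^2(\pi_n)$.

For $j\ge0$, define an operator that lowers the degree by $j+1$:
$$\Lambda_j=(\kappa-1)j\,\alpha_{j+1}+\sum_{r\ge1}q_r\alpha_{j+1+r}+\sum_{r=1}^{j}\alpha_r\alpha_{j+1-r}.$$
Define also
$$K_1=-\mathcal N^{-1}\sum_{k\ge1}q_k,\qquad K_2=\mathcal N^{-1}\sum_{k\ge1}\frac{q_k}{\kappa k}\sum_{j=0}^{k-1}(k-j)\alpha_j,$$
$$K_3=-\mathcal N^{-1}\sum_{k\ge1}\frac{q_k}{\kappa k}\sum_{j=0}^{k-1}(k-j)\Lambda_j.$$
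The $K_i$ do not depend on $n$, and none of them lowers the degree.

**Proposition 4.2.** *For $1\le k\le n$, in degrees at most $n-k$,*
$$\alpha_ku=-\kappa\epsilon k\,\partial_xu+\sum_{j=0}^{k-1}(k-j)\big(\epsilon^2x\,\alpha_j-\epsilon^3\Lambda_j\big)u.\tag{4.4}$$
*Consequently, in degrees at most $n$,*
$$u=F^n+\mathcal Ku,\qquad\mathcal K=\epsilon K_1D_1+\epsilon^2K_2D_2+\epsilon^3K_3D_3.\tag{4.5}$$

*Proof. Step 1.* Put $w=w_1$ and $a_k=\kappa k\,\partial/\partial p_k$, with $a_0=0$. For a symmetric polynomial $f$ written in power sums, the definition of $T_1$ gives
$$T_1f=\sum_{k\ge1}w^{k-1}a_kf,$$
$$T_1(w^jf)=\Big((\kappa-1)j\,w^{j-1}+\sum_{r=0}^{j-1}p_rw^{j-1-r}\Big)f+w^jT_1f,$$
where $p_0=n$.

The polynomials $w,p_1,\dots,p_{n-1}$ are algebraically independent. So, as long as only components of $\widehat\Phi$ of degree at most $n$ occur, we may take the coefficient of $w^{j-1}$ in the first relation of (4.1). For $j\ge1$ this gives
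$$\Big[\big(n+(\kappa-1)j\big)a_{j+1}+\sum_{r\ge1}p_ra_{j+1+r}+\sum_{r=1}^ja_ra_{j+1-r}+a_{j-1}-s\,a_j\Big]\widehat\Phi=0.$$
The second relation reads $\big(na_1+\sum_{r\ge1}p_ra_{r+1}\big)\widehat\Phi=-\kappa\,\partial_s\widehat\Phi$.

*Step 2.* Substitute $p_k=n^{k/2}q_k$, $a_k=n^{-k/2}\alpha_k$ and $s/\sqrt n=2+\epsilon^2x$. The two equations become
$$(\alpha_{j+1}-2\alpha_j+\alpha_{j-1})u=(\epsilon^2x\,\alpha_j-\epsilon^3\Lambda_j)u\quad(j\ge1),$$
$$\alpha_1u=-\kappa\epsilon\,\partial_xu-\epsilon^3\Lambda_0u.$$
Summing twice in $j$ yields (4.4). Finally, $\mathcal Nu=\sum_k(\kappa k)^{-1}q_k\alpha_ku$, and the kernel of $\mathcal N$ consists of the constants. This gives (4.5). ∎

Both sides of (4.4) vanish when $u$ is replaced by a constant independent of $x$. Likewise, $\mathcal K$ annihilates such constants.

## 5. Scaling and asymptotics of the operators $K_i$

We shall iterate (4.5). Each $K_1$ comes with a derivative in $x$, so we must balance the size of products of the $K_i$ against the growth of the derivatives of $u$. In this section $C$ depends only on $\kappa$. For a word $\mathbf i$ of length $M$, let $M_i$ count its letters $i$, and put $K_{\mathbf i}=K_{i_1}\cdots K_{i_M}$.

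### 5.1 Norms of products

**Lemma 5.1.** *For every word,*
$$\limsup_{L\to\infty}L^{-|\mathbf i|}\,\|\Pi_LK_{\mathbf i}\|\le C^MM^{-(3M_1+3M_2+2M_3)/2}.$$

*Proof. Step 1: three inequalities.* The operator $\sum_kq_k\alpha_k$ is $\kappa$ times the degree. Hence, for $f$ of degree at most $L$,
$$\sum_k\|\alpha_kf\|^2\le\kappa L\|f\|^2.\tag{5.1}$$
By duality, $\|\Pi_L\sum_rq_rf_r\|^2\le\kappa L\sum_r\|f_r\|^2$. Next,
$$\sum_j\|\Lambda_jf\|^2\le CL^3\|f\|^2.\tag{5.2}$$
Indeed, only $j<L$ contributes. The first term of $\Lambda_j$ is covered by (5.1). The second has norm at most $\kappa L$ for each $j$, by (5.1) and its dual. For the third, use Cauchy–Schwarz and $\sum_{r,r'}\|\alpha_r\alpha_{r'}f\|^2\le(\kappa L)^2\|f\|^2$.

Finally, suppose every monomial of every $f_k$ has at least $d-1$ factors, where $d\ge1$. Then
$$\Big\|\mathcal N^{-1}\sum_k\frac{q_kf_k}{\kappa k}\Big\|^2\le\frac1d\sum_k\frac{\|f_k\|^2}{\kappa k}.\tag{5.3}$$
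This is dual to the identity $\sum_k\|\alpha_k\mathcal N^{-1}g\|^2/(\kappa k)=\langle g,\mathcal N^{-1}g\rangle$, applied to $g$ whose monomials have at least $d$ factors.

*Step 2: one letter.* If the monomials of $f$ have at least $d-1$ factors, (5.3) gives
$$\|\Pi_LK_1f\|^2\le\frac\kappa d\sum_{h=1}^Lh\,\|\Pi_{L-h}f\|^2.$$
For $K_3$, use (5.3) with $d=1$, followed by Cauchy–Schwarz in $j$:
$$\|\Pi_LK_3f\|^2\le\frac1\kappa\sum_{0\le j<k\le L}(k-j)^2\,\|\Pi_{L-k}\Lambda_jf\|^2.$$
Put $h=k-j$, so that $\Pi_{L-k}\Lambda_j=\Lambda_j\Pi_{L-h+1}$, and sum over $j$ by (5.2). The same argument with (5.1) treats $K_2$. We obtain
$$\|\Pi_LK_if\|^2\le CL^{2i-3}\sum_{h=1}^Lh^2\,\|\Pi_{L-h+1}f\|^2,\qquad i=2,3.$$

*Step 3: iteration.* The operator $K_1$ adds one factor to a monomial, $K_2$ preserves the number of factors, and $K_3$ removes at most one. At the $r$-th application of $K_1$ we may therefore take $d=\max(1,r-M_3)$. The product of these numbers is $((M_1-M_3)_+)!$.

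The remaining sum runs over $h_1+\dots+h_M\le L+M$, with a weight $h_a$ for each letter $1$ and $h_a^2$ for each other letter. By Dirichlet's integral, it is asymptotic to $2^{M_2+M_3}L^P/P!$, where $P=2M_1+3M_2+3M_3$. Since $P+M_2+3M_3=2|\mathbf i|$, we get
$$\limsup_{L\to\infty}L^{-2|\mathbf i|}\,\|\Pi_LK_{\mathbf i}\|^2\le\frac{C^M}{P!\,((M_1-M_3)_+)!}.$$
Apply $r!\ge e^{-M}M^r$ to both factorials. ∎

### 5.2 Inner products

**Lemma 5.2.** *With $r=|\mathbf i|+|\mathbf j|$,*
$$\lim_{L\to\infty}L^{-r}\,\langle\Pi_LK_{\mathbf i}1,K_{\mathbf j}1\rangle=b_{\mathbf i,\mathbf j}/r!.$$

*Proof.* Describe $f$ by the symmetric functions $f_d(k_1,\dots,k_d)=\alpha_{k_1}\cdots\alpha_{k_d}f|_{q=0}$. Then
$$\langle\Pi_Lf,g\rangle=\sum_d\frac1{d!}\sum_{k_1+\dots+k_d\le L}\frac{f_d\,g_d}{\prod_a\kappa k_a}.\tag{5.4}$$

From the definitions, $(K_if)_d$ is the average, over the choice of one variable $k$, of the following expressions. Here $k'$ denotes the other variables.
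$$K_1:\ -\kappa k\,f_{d-1}(k'),\qquad\qquad K_2:\ \sum_{j=1}^{k-1}(k-j)f_d(j,k'),$$
$$K_3:\ -\sum_{j=0}^{k-1}(k-j)\Big[(\kappa-1)jf_d(j+1,k')+\kappa\sum_ak'_af_{d-1}\big(k'+(j+1)e_a\big)+\sum_{i=1}^jf_{d+1}(i,j+1-i,k')\Big].$$

These are the formulas of Section 2 with sums in place of integrals. Summing a polynomial gives a polynomial whose leading part is the corresponding integral. By induction, $(K_{\mathbf i}1)_d$ is a polynomial of degree at most $|\mathbf i|$, divisible by $k_1\cdots k_d$, whose part of degree $|\mathbf i|$ is $(\mathsf K_{\mathbf i}\mathbf 1)_d$. It vanishes when $d$ exceeds the length of the word.

Thus (5.4), divided by $L^r$, is a Riemann sum over the unit simplex. By homogeneity, the limiting integral is (2.2) divided by $r!$. ∎

### 5.3 Derivatives in the spectral variable

Identity (4.4) can also be solved for $\partial_xu$. This bounds derivatives in low degrees by the function itself in slightly higher degrees. Put $\sigma^n=\sqrt{F^n(1-F^n)}$.

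**Lemma 5.3.** *Given $E_0,\eta>0$, there is a constant $C_1$ with $\eta C_1^{3/2}\ge1$ and the following property. Fix $b\ge0$ and let $L=\lfloor E_0/\epsilon\rfloor$. At a point $x$, let $c$ be the number $F^n(x)$, held fixed under differentiation. Then, locally uniformly in $x$,*
$$\max_{i\le b}\|\Pi_L\partial_x^i(u-c)\|\le(1+o(1))\,\big(\eta\,(b+|x|+C_1)^{3/2}\big)^b\,\sigma^n(x).$$

*Proof.* Let $\Delta\ge1$, to be chosen, and put $\bar E=E_0+\Delta+1$. Consider integers $L'\geq0$ and $h\ge1$ with $\epsilon(L'+h)\le\bar E$, and put $\delta=\epsilon h$.

Apply $\Pi_{L'}$ to (4.4), multiply by $k$, sum over $1\le k\le h$, and divide by $\kappa\epsilon\sum_{k\le h}k^2$. The result is
$$\Pi_{L'}\partial_x(u-c)=(S_0+xS_1)\,\Pi_{L'+h}(u-c),\tag{5.5}$$
where $S_0,S_1$ do not depend on $x$. By Cauchy–Schwarz, (5.1) and (5.2),
$$\|S_0\|\le C\bar E^{1/2}\big(\delta^{-3/2}+\delta^{1/2}\bar E\big),\qquad\|S_1\|\le C\bar E^{1/2}\delta^{1/2}.$$

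Put $B=b+|x|+C_1$ with $C_1\ge\bar E+\Delta^2$. At the given point choose $h=\lceil\Delta/(\epsilon B)\rceil$, so that $\delta\to\Delta/B$. For large $n$ we have $\epsilon(L+bh)\le\bar E$ and
$$\|S_0\|+(|x|+b)\|S_1\|\le C\bar E^{1/2}\delta^{-3/2}\big(1+\delta^2(\bar E+|x|+b)\big)\le3C\bar E^{1/2}\Delta^{-3/2}B^{3/2}.$$
Choose $\Delta$ so large that the right side is at most $\eta B^{3/2}$. Then enlarge $C_1$ so that $\eta C_1^{3/2}\ge1$.

Define $N_j=\max_{i\le j}\|\Pi_{L+(b-j)h}\partial_x^i(u-c)\|$ for $0\le j\le b$. Differentiating (5.5) up to $j$ times gives $N_{j+1}\le\eta B^{3/2}N_j$ for $j<b$. By (4.3) and Parseval's identity, $N_0\le(1+o(1))\sigma^n(x)$. ∎

The constant term of $u$ is $F^n$, so every derivative of $F^n$ is locally bounded uniformly in $n$. By [RRV] and the Arzelà–Ascoli theorem, $F_\ell$ is smooth and $F^n\to F_\ell$ locally uniformly with all derivatives. Moreover,
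$$|F_\ell^{(b)}(x)|\le C_b(1+|x|)^{3b/2}\sigma_\ell(x),\qquad b\ge1.\tag{5.6}$$

### 5.4 Convergence of the iteration

**Proposition 5.4.** *Let $0<E<E_0$ and $\epsilon L\to E$, with $\eta,C_1,c$ as in Lemma 5.3. Then*
$$\sum_{\mathbf i\ \text{of length }M}\ \limsup_{n\to\infty}\ \epsilon^{|\mathbf i|}\,\|\Pi_LK_{\mathbf i}\|\;\|\Pi_LD_{\mathbf i}(u-c)\|\le\Theta_M(x),$$
*where*
$$\Theta_M(x)=\Big[C\Big(\eta E+\frac{E^2+E^3}{\sqrt M}\Big)\Big]^M\Big(1+\frac{|x|+C_1}M\Big)^{3M/2}\sigma_\ell(x).$$

*Proof.* Put $\bar M=M+|x|+C_1$. Repeated use of $\partial^b(xf)=x\,\partial^bf+b\,\partial^{b-1}f$, followed by Lemma 5.3, gives
$$\limsup_n\|\Pi_LD_{\mathbf i}(u-c)\|\le\bar M^{M_2}\big(\eta\bar M^{3/2}\big)^{M_1}\sigma_\ell(x).$$
By Lemma 5.1, the term indexed by $\mathbf i$ is therefore at most
$$C^ME^{|\mathbf i|}\,\eta^{M_1}M^{-(M_2+M_3)/2}\,(\bar M/M)^{3M/2}\,\sigma_\ell(x).$$
Sum over the words. ∎

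We use two choices of the parameters.

- For arbitrary $E$, take $E_0=E+1$ and $\eta=1/(4CE)$. Since $(\bar M/M)^{3M/2}\le e^{3(|x|+C_1)/2}$,
$$\sum_M\Theta_M(x)<\infty.\tag{5.7}$$
- For $E\le1$, take $E_0=2$ and $\eta=1$. Then
$$\Theta_M(x)\le C_ME^M(1+|x|)^{3M/2}\sigma_\ell(x).\tag{5.8}$$

## 6. Proof of the main Theorem 2.1

Let $u(x)$ be the series of Section 4 for $(n_1,\ell)$, and let $v(y)$ be the series for $(n_2,\ell')$. Call their constant terms $F^{n_1}(x)$ and $G^{n_2}(y)$. By (2.1), $n_i-m=O(m^{2/3})$, so $n_i/m\to1$. For $E>0$ put $L=\lfloor Em^{1/3}\rfloor$ and
$$V_m(E)=\langle\Pi_Lu,v\rangle-F^{n_1}(x)G^{n_2}(y).$$
By (4.3) and Cauchy–Schwarz, the total variation of $V_m$ on any fixed bounded interval is at most $\sigma_\ell(x)\sigma_{\ell'}(y)+o(1)$.

*Step 1: the limit of $V_m$.* Iterate (4.5), with $\epsilon=n_1^{-1/3}$. In degrees at most $n_1$,
$$u-F^{n_1}=\sum_{\mathbf i\ \text{of length}<M}\epsilon^{|\mathbf i|}\,(D_{\mathbf i}F^{n_1})\,K_{\mathbf i}1+\mathcal K^M(u-c).\tag{6.1}$$
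The same holds for $v$.

The $K_i$ do not lower degrees. So Proposition 5.4 bounds the norm of $\Pi_L\mathcal K^M(u-c)$ by $\Theta_M(x)+o(1)$. It also bounds the sum of the norms of the projected terms of length $M'$ in (6.1) by $\Theta_{M'}(x)+o(1)$. Indeed, only words ending in $1$ contribute, and for these $D_{\mathbf i}F^{n_1}$ is the constant term of $D_{\mathbf i}(u-c)$.

By Lemma 5.2 and the convergence of derivatives, the contribution of a pair of words to $V_m(E)$ tends to
$$\frac{E^{|\mathbf i|+|\mathbf j|}}{(|\mathbf i|+|\mathbf j|)!}\,b_{\mathbf i,\mathbf j}\;D_{\mathbf i}F_\ell(x)\;D_{\mathbf j}F_{\ell'}(y).\tag{6.2}$$
By (5.7), these limits are absolutely summable and the remainders vanish as $M\to\infty$. Therefore
$$V_m(E)\longrightarrow V(E):=\sum_{j\ge2}\frac{E^j}{j!}\,\mathcal B_j[F_\ell F_{\ell'}].$$
The series converges absolutely for every $E>0$, so $V$ and $\varrho=V'$ are entire. The bound on the total variation passes to the limit, and gives $\int_0^\infty|\varrho|\,dE\le\sigma_\ell(x)\sigma_{\ell'}(y)$.

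*Step 2: the weights $\theta_\mu$.* Each factor in $\theta_\mu$ lies in $[0,1]$. If $|\mathrm{ct}(\square)|=O(m^{1/3})$, then (2.1) shows that the factor equals $\exp(-m^{-1/3}(\tau+o(1)))$. Hence, uniformly for $|\mu|\le L$,
$$\theta_\mu=e^{-\tau|\mu|m^{-1/3}}+o(1).$$
A larger partition contains one with exactly $L$ boxes. So $\theta_\mu\le e^{-\tau E}+o(1)$ uniformly for $|\mu|>L$.

*Step 3: conclusion.* Let $P_m$ be the probability in the theorem. The sums $\sum\phi_\mu^2$ and $\sum\psi_\mu^2$ are at most $1$. Proposition 3.1, (4.3) and Step 2 therefore give
$$\Big|P_m-F^{n_1}G^{n_2}-\int_{(0,E]}e^{-\tau E'}dV_m(E')\Big|\le e^{-\tau E}+o(1).$$
Integrate by parts and apply Step 1 with bounded convergence. The integral tends to $\int_0^Ee^{-\tau E'}\varrho(E')\,dE'$. Letting $E\to\infty$ proves (2.3). ∎

## 7. The expansion for distant times and proof of Theorem 2.2

*Step 1: the remainder.* For $E\le1$, use (6.1) with (5.8) in place of (5.7). Every pair of words with $|\mathbf i|+|\mathbf j|<M$ occurs in the explicit part. The other explicit terms (6.2) are bounded by (5.6). With $C$ now depending on $M$, we obtain
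$$\Big|V(E)-\sum_{j=2}^{M-1}\frac{E^j}{j!}\mathcal B_j[F_\ell F_{\ell'}]\Big|\le CE^M(1+|x|)^C(1+|y|)^C\sigma_\ell(x)\sigma_{\ell'}(y).$$
The same bound holds for $E\ge1$, by (5.6) and $|V|\le\sigma_\ell\sigma_{\ell'}$. Since
$$R_\tau-F_\ell F_{\ell'}=\tau\int_0^\infty e^{-\tau E}V(E)\,dE,$$
the estimate (2.4) follows.

*Step 2: the first operators.* The words of weight at most $3$ that end in $1$ are listed below. Each has a single nonzero component.

| $\mathbf i$ | $\mathsf K_{\mathbf i}\mathbf 1$ | $D_{\mathbf i}$ |
|---|---|---|
| $1$ | $f_1=-\kappa\xi$ | $\partial_x$ |
| $11$ | $f_2=\kappa^2\xi_1\xi_2$ | $\partial_x^2$ |
| $21$ | $f_1=-\kappa\xi^3/6$ | $x\partial_x$ |
| $111$ | $f_3=-\kappa^3\xi_1\xi_2\xi_3$ | $\partial_x^3$ |

In weight $4$, only the word $31$ can have a component with $d=1$. That component is $\kappa(\kappa-1)\xi^4/12$, and $D_{31}=\partial_x$. Up to symmetry, the only pairs of total weight at most $5$ that contribute to (2.2) give
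$$b_{1,1}=\kappa,\qquad b_{1,21}=\kappa,\qquad b_{11,11}=\kappa^2/2,\qquad b_{1,31}=2\kappa(1-\kappa).$$
These are the stated operators.

If $\kappa=1$, the first term of $\mathsf K_3$ vanishes. Then $\mathsf K_1$ and $\mathsf K_3$ change the parity of $d$, while $\mathsf K_2$ preserves it. So $(\mathsf K_{\mathbf i}\mathbf 1)_d=0$ unless $d\equiv|\mathbf i|\pmod2$, and $\mathcal B_j=0$ for odd $j$.

*Step 3: the covariance.* The function $\sigma_\ell$ decays faster than any power. On the right, this follows from $F_\ell\ge F_1$ and the bound $1-F_1(x)\le e^{-cx^{3/2}}$ for large $x$ [RRV].

On the left, $F_\ell$ is the law of minus the $\ell$-th lowest eigenvalue of the operator $-\partial_z^2+z+2\beta^{-1/2}B'(z)$ on the half-line [RRV]. Apply the min–max principle with $\ell$ smooth test functions of disjoint compact supports. It bounds this eigenvalue above by the maximum of $\ell$ Gaussian variables.

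We may therefore integrate (2.4) over the plane, using Hoeffding's identity
$$\operatorname{Cov}\big(\mathcal A_\ell(0),\mathcal A_{\ell'}(\tau)\big)=\iint(R_\tau-F_\ell F_{\ell'})\,dx\,dy.$$
By (5.6), $F_\ell'$ is a Schwartz function. For a word ending in $1$, integration by parts expresses $\int D_{\mathbf i}F_\ell\,dx$ as an integer combination of moments of $F_\ell$. This proves the statement on the coefficients, and Step 2 gives (2.5). ∎

## 8. Epilogue: $\beta=2$ versus $\beta\ne2$

For $\beta=2$, the operators $\mathcal B_2$ and $\mathcal B_4$ reproduce the terms of [AvM1, Wi]. Theorem 2.2 extends the pattern of [ST] from order ten to all orders, and to all pairs of lines. For every other $\beta$, an odd power appears at order $\tau^{-5}$.

For $\beta=1$ and $\ell=\ell'=1$, formula (2.3) expresses the two-time law of the largest GOE eigenvalue through the GOE Tracy–Widom law, and hence through Painlevé II. Its covariance is
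$$2\tau^{-2}+4m_1\tau^{-4}-8\tau^{-5}+O(\tau^{-6}).$$
The covariance of the Airy$_1$ process of surface growth decays like $\exp(-(\frac43+o(1))\tau^3)$ [BBF]. So no rescaling identifies the two processes, in agreement with the numerical conclusion of [BFP].

The limit $\kappa\to0$ offers a formal check, which is not used in the proofs. The components with $d=1$ then solve $f''(\xi)=(x+\xi)f(\xi)$ with $f(0)=0$. At a zero $x$ of the Airy function, $f$ is a multiple of $\mathrm{Ai}(x+\xi)$. These are the functions that appear in the covariance of [GK].

Our results concern one line at each of two times. We have not treated three or more times, which would require all matrix elements of multiplication by $\Phi$ in the Hermite basis.

## References

- [AvM1] M. Adler, P. van Moerbeke, *PDEs for the joint distributions of the Dyson, Airy and Sine processes*, Ann. Probab. 33 (2005).
- [AvM2] M. Adler, P. van Moerbeke, *Transversal Cusp-Airy versus Cusp-Airy for lozenge tilings*, arXiv:2601.19685.
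- [BF] T. Baker, P. Forrester, *The Calogero–Sutherland model and generalized classical polynomials*, Comm. Math. Phys. 188 (1997).
- [BBF] R. Basu, O. Busani, P. Ferrari, *On the exponent governing the correlation decay of the Airy$_1$ process*, Comm. Math. Phys. 398 (2023).
- [BV] A. Bloemendal, B. Virág, *Limits of spiked random matrices I, II*, arXiv:1011.1877 and 1109.3704.
- [Bo] F. Bornemann, *Asymptotic expansions of the limit laws of Gaussian and Laguerre (Wishart) ensembles at the soft edge*, arXiv:2403.07628.
- [BFP] F. Bornemann, P. Ferrari, M. Prähofer, *The Airy$_1$ process is not the limit of the largest eigenvalue in GOE matrix diffusion*, J. Stat. Phys. 133 (2008).
- [CL] E. Cépa, D. Lépingle, *Diffusing particles with electrostatic repulsion*, Probab. Theory Related Fields 107 (1997).
- [Du] C. Dunkl, *Integral kernels with reflection group invariance*, Canad. J. Math. 43 (1991).
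- [GK] V. Gorin, V. Kleptsyn, *Universal objects of the infinite beta random matrix theory*, J. Eur. Math. Soc. 26 (2024).
- [GS] V. Gorin, M. Shkolnikov, *Multilevel Dyson Brownian motions via Jack polynomials*, Probab. Theory Related Fields 163 (2015).
- [GXZ] V. Gorin, J. Xu, L. Zhang, *Airy$_\beta$ line ensemble and its Laplace transform*, preprint (2024).
- [Ha] Z. N. C. Ha, *Exact dynamical correlation functions of Calogero–Sutherland model and one-dimensional fractional statistics*, Phys. Rev. Lett. 73 (1994).
- [HZ] J. Huang, L. Zhang, *A convergence framework for Airy$_\beta$ line ensemble via pole evolution*, preprint (2024).
- [La] B. Landon, *Edge scaling limit of Dyson Brownian motion at equilibrium for general $\beta\ge1$*, preprint (2020).
- [Ma] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.
- [Mu] R. Muirhead, *Systems of partial differential equations for hypergeometric functions of matrix argument*, Ann. Math. Statist. 41 (1970).
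- [OO] A. Okounkov, G. Olshanski, *Shifted Jack polynomials, binomial formula, and applications*, Math. Res. Lett. 4 (1997).
- [PS] M. Prähofer, H. Spohn, *Scale invariance of the PNG droplet and the Airy process*, J. Stat. Phys. 108 (2002).
- [RRV] J. Ramírez, B. Rider, B. Virág, *Beta ensembles, stochastic Airy spectrum, and a diffusion*, J. Amer. Math. Soc. 24 (2011).
- [Rö] M. Rösler, *Generalized Hermite polynomials and the heat equation for Dunkl operators*, Comm. Math. Phys. 192 (1998).
- [SV] A. Sergeev, A. Veselov, *Dunkl operators at infinity and Calogero–Moser systems*, Int. Math. Res. Not. (2015).
- [ST] G. Shinault, C. Tracy, *Asymptotics for the covariance of the Airy$_2$ process*, J. Stat. Phys. 143 (2011).
- [So] S. Sodin, *A limit theorem at the spectral edge for corners of time-dependent Wigner matrices*, Int. Math. Res. Not. (2015).
- [TW] C. Tracy, H. Widom, *On orthogonal and symplectic matrix ensembles*, Comm. Math. Phys. 177 (1996).
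- [Wi] H. Widom, *On asymptotics for the Airy process*, J. Stat. Phys. 115 (2004).

*Mathematics Subject Classification.* Primary: 60B20; secondary: 60K35, 33C52. *Keywords:* Airy$_\beta$ line ensemble, Dyson Brownian motion, Dunkl operators, Tracy–Widom laws.
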